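\documentclass[12pt]{amsart}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hn}{\mathcal{H}^{n}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\diam}{\operatorname{diam}}
\def\Xint#1{\mathchoice
{\XXint\displaystyle\textstyle{#1}}%
{\XXint\textstyle\scriptstyle{#1}}%
{\XXint\scriptstyle\scriptscriptstyle{#1}}%
{\XXint\scriptscriptstyle\scriptscriptstyle{#1}}%
\!\int}
\def\XXint#1#2#3{{\setbox0=\hbox{$#1{#2#3}{\int}$ }
\vcenter{\hbox{$#2#3$ }}\kern-.57\wd0}}
\def\dashint{\Xint-}
\numberwithin{equation}{section}

\begin{document}
\title[The sharp exponent for bi-Lipschitz parameterizations]{Poincar\'e-type inequalities and the sharp exponent for bi-Lipschitz parameterizations}
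\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
J. Merhej proved that an $n$-Ahlfors regular rectifiable set with a Poincar\'e inequality lies locally in a bi-Lipschitz image of a plane, provided that the mean oscillation $\alpha(x,r)$ of its tangent planes makes $\int_0^1\alpha(x,r)^2\,dr/r$ uniformly small. We remove the smallness assumption: if this integral is bounded, then a bounded number of such images cover the set, and locally one is enough when $\alpha$ is small. Neither Ahlfors regularity nor rectifiability is needed. We then prove that the exponent $2$ is optimal for every $n\ge2$. With any larger exponent, even countably many bi-Lipschitz images may fail to cover the set. The same construction shows that chord-arc surfaces with small constant need not have bi-Lipschitz parameterizations, which answers Question 7 of Heinonen and Semmes.
\end{abstract}

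\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A bi-Lipschitz parameterization transfers first order analysis from Euclidean space to a non-smooth set, so one would like to know how much flatness is needed to produce one. Reifenberg \cite{Re} obtained bi-H\"older parameterizations for sets that are uniformly close to $n$-planes at all locations and scales. Toro \cite{To}, and later David and Toro \cite{DT}, obtained bi-Lipschitz ones when the errors of approximation are square summable over the scales. Semmes \cite{Se1,Se2} measured flatness in another way, by the mean oscillation of the unit normal. Merhej \cite{M1,M2} connected these two points of view, for sets that may have holes, by means of a Poincar\'e inequality.

To state her result, let $M\subset\R^{n+d}$ be an $n$-Ahlfors regular rectifiable set with constant $C_M$, let $\mu$ be the restriction of $\Hn$ to $M$, and let $\pi(y)$ be the orthogonal projection onto the approximate tangent plane $T_yM$. Write $f_{x,r}$ and $A_{x,r}$ for the $\mu$-averages over $B_r(x)$ of a function $f$ and of the matrix $\pi$. The Poincar\'e inequality in question is
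\begin{equation}\label{PI}
\dashint_{B_r(x)}|f-f_{x,r}|\,d\mu\le C_P\,r\Big(\,\dashint_{B_{\lambda r}(x)}|\nabla^Mf|^p\,d\mu\Big)^{1/p}
\end{equation}
for $x\in M$, $r>0$ and Lipschitz $f$, where $\lambda\ge1$ and $\nabla^M$ is the tangential gradient. The oscillation of the tangent planes is measured, in the Frobenius norm, by
\begin{equation}\label{alpha}
\alpha_p(x,r)=\Big(\,\dashint_{B_r(x)}|\pi(y)-A_{x,r}|^p\,d\mu(y)\Big)^{1/p}.
\end{equation}

\begin{theorem}[see \cite{M2}, Theorem 1.2]\label{Merhej}
Let $0\in M\subset B_2(0)$ be as above, and assume \eqref{PI} with $p=2$. There are constants $\epsilon_0,K,C_0$ depending on $n,d,C_M,C_P$, and $\theta_0=\theta_0(\lambda)$, with the following property. If
\begin{equation}\label{small}
\int_0^1\alpha_2(x,r)^2\,\frac{dr}r<\epsilon_0^2\qquad\text{for }x\in M\cap B_1(0),
\end{equation}
then $M\cap B_{\theta_0}(0)\subset g(\Sigma_0)$ for an $n$-plane $\Sigma_0$ and a $K$-bi-Lipschitz bijection $g$ of $\R^{n+d}$ that satisfy, with $\epsilon=\epsilon_0$,
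\begin{equation}\label{concl}
g(z)=z\ \text{ if }d(z,\Sigma_0)\ge2,\qquad |g(z)-z|\le C_0\epsilon,\qquad g(\Sigma_0)\text{ is $C_0\epsilon$-Reifenberg flat.}
\end{equation}
\end{theorem}

Azzam \cite{Az} has since shown that, for $n\ge2$, an $n$-Ahlfors regular set with a $(1,n)$-Poincar\'e inequality is uniformly rectifiable, with no hypothesis on $\alpha_p$. That conclusion concerns big pieces of the set, whereas here we want to cover all of its points.

Our first theorem replaces the small bound in \eqref{small} by an arbitrary one, and it holds in a wider setting. Let $\mu$ be a Radon measure on $\R^{n+d}$ with support $M$, and let $\pi$ be any Borel field of orthogonal projections of rank $n$ on $M$. Define $\alpha_p$ by \eqref{alpha}, and let $c_{x,r}$ be the center of mass of $\mu$ in $B_r(x)$. For $x\in M$, $0<r\le1$ and $v\in\R^{n+d}$, we assume only that
\begin{gather}
\mu(B_{2r}(x))\le C_D\,\mu(B_r(x)),\label{D}\\
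\dashint_{B_r(x)}|\langle y-c_{x,r},v\rangle|\,d\mu(y)\le C_P\,r\Big(\,\dashint_{B_{\lambda r}(x)}|\pi(y)v|^p\,d\mu(y)\Big)^{1/p}.\label{P}
\end{gather}
In the earlier setting, \eqref{P} is \eqref{PI} for linear functions.

\begin{theorem}\label{main}
Let $1\le p<\infty$, and assume \eqref{D} and \eqref{P}. Let $N<\infty$, and let $E\subset M\cap B_1(0)$ satisfy
\begin{equation}\label{Dini}
\int_0^1\alpha_p(x,r)^2\,\frac{dr}r\le N\qquad\text{for }x\in E.
\end{equation}
Then the following hold with $K=K(n,d,C_D,C_P,N)$.
\begin{enumerate}[(i)]
\item There are $n$-planes $\Sigma_i$ and $K$-bi-Lipschitz bijections $g_i$ of $\R^{n+d}$, at most $C(n,d,C_D,C_P,N,\lambda)$ in number, such that $E\subset\bigcup_ig_i(\Sigma_i)$.
\item There are positive constants $\epsilon_0,C_0$ depending on $n,d,C_D,C_P$, and $\theta_0=\theta_0(\lambda)$, with the following property. If $\alpha_p(x,r)\le\epsilon\le\epsilon_0$ for $x\in E$ and $r\le\frac12$, then $E\cap B_{\theta_0}(0)\subset g(\Sigma_0)$ for one $n$-plane $\Sigma_0$ and one $K$-bi-Lipschitz bijection $g$ satisfying \eqref{concl}.
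\end{enumerate}
\end{theorem}

Part (ii) contains Theorem \ref{Merhej}. For sets that are assumed to be Reifenberg flat, statements of the same kind are in \cite[Theorem 1.18 and Corollary 13.46]{DT}. In part (i) nothing is assumed to be small, and a round sphere shows that one image need not suffice.

One would like to go further and weaken the summability in \eqref{Dini}, or drop it and keep only the smallness of $\alpha_p$. The snowflakes that explain the exponent $2$ in \cite{DT} do not rule this out, because they are not Ahlfors regular of the right dimension. Moreover, a chord-arc curve is parameterized by arc length, with no summability condition at all. Our second theorem shows that for $n\ge2$ the exponent cannot be increased. Put
\begin{equation}\label{omega}
\omega(r)=\frac{\log^2(100+|\log r|)}{\sqrt{100+|\log r|}},\qquad0<r\le1.
\end{equation}
This function is increasing, it tends to $0$ with $r$, and $\int_0^1\omega(r)^q\,dr/r<\infty$ for every $q>2$.

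\begin{theorem}\label{sharp}
Let $n\ge2$, $d\ge1$, $1\le p<\infty$ and $\delta>0$. There is a closed topological $n$-disk $M\subset B_2(0)\subset\R^{n+d}$ containing the origin, with the following properties.
\begin{enumerate}[(i)]
\item $M$ is rectifiable and $n$-Ahlfors regular, and it satisfies \eqref{PI} with exponent $1$, hence with every exponent. The constants $C_M,C_P,\lambda$ depend only on $n$ and $p$.
\item $\alpha_p(x,r)\le\delta\,\omega(r)$ for $x\in M$ and $0<r\le1$. In particular,
\[
\sup_{x\in M}\int_0^1\alpha_p(x,r)^q\,\frac{dr}r\le C(q)\,\delta^q\qquad\text{for every }q>2.
\]
\item For no $\theta>0$ can $M\cap B_\theta(0)$ be covered by countably many bi-Lipschitz images of $\R^n$.
\end{enumerate}
\end{theorem}

So Theorem \ref{Merhej} and both parts of Theorem \ref{main} fail if the square is replaced by any higher power. The surfaces from which $M$ is built belong to the following class of Semmes.

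\begin{definition}
A connected hypersurface $M\subset\R^{n+1}$, smoothly embedded also at infinity and with unit normal $\nu$, is a \emph{chord-arc surface with constant $\gamma$} if
\begin{equation}\label{cassc}
\dashint_{B_r(x)}|\nu-\nu_{x,r}|\,d\mu\le\gamma\qquad\text{and}\qquad|\langle y-x,\nu_{x,r}\rangle|\le\gamma r
\end{equation}
for all $x\in M$, $r>0$ and $y\in M\cap B_r(x)$.
\end{definition}

Heinonen and Semmes \cite[Question 7]{HS} asked whether these surfaces have bi-Lipschitz parameterizations when $\gamma$ is small. Smoothness is only an a priori assumption here, and the bounds should not depend on it. The question is listed as open in the survey \cite{DPT}. The answer is no in every dimension $n\ge2$.

\begin{theorem}\label{Q7}
Let $n\ge2$ and $\gamma>0$. For every $L\ge1$ there is a chord-arc surface with constant $\gamma$ in $\R^{n+1}$, equal to a hyperplane outside a compact set, that is not an $L$-bi-Lipschitz image of $\R^n$. There is also a properly embedded $C^\infty$ hypersurface, diffeomorphic to $\R^n$, that satisfies \eqref{cassc} and is not a bi-Lipschitz image of $\R^n$ with any constant.
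\end{theorem}

Ahlfors regular spaces without bi-Lipschitz parameterizations were constructed by Semmes \cite{Se4}, Laakso \cite{La} and Bishop \cite{Bi}. Bishop's surface in $\R^3$ is the closest to ours. We use his idea that the holes of a carpet can remove almost all of the area while curves avoid them at little cost. Forcing the stretch of a map to grow from one scale to the next is the method of Burago and Kleiner \cite{BK} and McMullen \cite{Mc}, and looking for almost maximal stretch inside a small set goes back to Preiss \cite{Pr}. To reach every $q>2$, we need a small set that detects the stretch up to an error $\kappa$ and involves only a power of $\log(1/\kappa)$ dyadic scales. We obtain it as a union of anisotropic carpets, one for each direction in a fine net and each size of the error.

Our results determine the critical exponent, but they leave an iterated logarithm undecided. For a bound $\alpha_p(x,r)\lesssim(\log\frac1r)^{-1/2}(\log\log\frac1r)^{s}$ as $r\to0$, Theorem \ref{main} applies when $s<-\frac12$, and Theorem \ref{sharp} gives counterexamples when $s\ge2$.

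Section \ref{pre} fixes the notation, and Section \ref{pos} contains the proof of Theorem \ref{main}. The small set is constructed in Section \ref{carpet}. We use it to prove Theorem \ref{Q7} in Section \ref{blocks} and Theorem \ref{sharp} in Section \ref{opt}.

\section{Preliminaries}\label{pre}

Open and closed balls are written $B_r(x)$ and $\bar B_r(x)$. The letters $c$ and $C$ stand for positive constants, whose dependence is stated in each section. We identify $\R^n$ with $\R^n\times\{0\}$, write $|A|$ for the Lebesgue measure of $A\subset\R^n$, and put
\[
Q(s)=[-\tfrac12+s,\tfrac12-s]^n,\qquad Q_0=Q(0).
\]

\begin{definition}
The \emph{stretch} of a map $f$ on a pair of distinct points is
\[
\st_f(x,y)=\frac{|f(x)-f(y)|}{|x-y|}.
\]
The map is \emph{$L$-bi-Lipschitz} if all of its stretches lie in $[1/L,L]$.
\end{definition}

\begin{definition}
A closed set $M$ is \emph{$n$-Ahlfors regular} with constant $C_M$ if $C_M^{-1}r^n\le\Hn(M\cap B_r(x))\le C_Mr^n$ for $x\in M$ and $0<r\le1$.
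\end{definition}

\begin{definition}
For sets $X,Y$ that meet $B_r(x)$, let
\[
d_{x,r}(X,Y)=\frac1r\max\Big\{\sup_{y\in X\cap B_r(x)}d(y,Y),\ \sup_{y\in Y\cap B_r(x)}d(y,X)\Big\}.
\]
A closed set $X$ is \emph{$\epsilon$-Reifenberg flat} if for all $x\in X$ and $r>0$ some $n$-plane $P$ through $x$ has $d_{x,r}(X,P)\le\epsilon$.
\end{definition}

For an affine $n$-plane $P$, let $\Pi_P$ be the orthogonal projection onto $P$ and let $\pi_P$ be its linear part. We compare planes with the metrics
\[
D_{x,r}(P,P')=r^{-1}|\Pi_P(x)-\Pi_{P'}(x)|+|\pi_P-\pi_{P'}|.
\]
Since $\Pi_P-\Pi_{P'}$ is affine,
\begin{equation}\label{planes}
d_{x,r}\le D_{x,r}\qquad\text{and}\qquad D_{y,s}\le\frac{r+s+|x-y|}{s}\,D_{x,r}.
\end{equation}

Assume \eqref{D}. If $x,y\in M$ and $|x-y|+s\le r\le1$, then $\mu(B_r(x))\le C\mu(B_s(y))$, where $C$ depends on $C_D$ and on an upper bound for $r/s$. Hence
\begin{equation}\label{mono}
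\alpha_p(y,s)\le2\Big(\,\dashint_{B_s(y)}|\pi-A_{x,r}|^p\,d\mu\Big)^{1/p}\le C\alpha_p(x,r).
\end{equation}
In particular,
\begin{equation}\label{onescale}
\alpha_p(x,r)^2\le C(C_D)\int_r^{2r}\alpha_p(x,s)^2\,\frac{ds}s\qquad\text{for }r\le\tfrac12.
\end{equation}

\section{Bi-Lipschitz parameterizations without smallness}\label{pos}

In this section we prove Theorem \ref{main}. As in \cite{M2}, we apply the Poincar\'e inequality to linear functions to obtain approximating planes, and then use the construction of David and Toro. That construction requires nearby planes to be close. To arrange this in part (i), we split $E$ by a coding argument of the kind introduced by Jones \cite{Jo}.

Unless otherwise indicated, constants depend on $n,d,C_D,C_P$. Set
\[
r_k=\frac{10^{-k}}{600\lambda},\qquad a_k(x)=\alpha_p(x,300\lambda r_k),\qquad k\ge0.
\]
By \eqref{Dini} and \eqref{onescale},
\begin{equation}\label{sum}
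\sum_{k\ge0}a_k(x)^2\le CN\qquad\text{for }x\in E.
\end{equation}

\begin{lemma}\label{choose}
There are $n$-planes $P_k(x)$, for $x\in M$ and $k\ge0$, such that $d(x,P_k(x))\le r_k/10$ and
\begin{equation}\label{compare}
D_{x,r_k}(P_k(x),P_l(y))\le Ca_k(x)
\end{equation}
whenever $x,y\in M$, $|x-y|\le200r_k$ and $l\in\{k,k+1\}$.
\end{lemma}

\begin{proof}
Let $\hat\pi_{x,r}$ be an orthogonal projection of rank $n$ nearest to $A_{x,r}$. Then $|\hat\pi_{x,r}-A_{x,r}|\le|\pi(z)-A_{x,r}|$ for every $z$, so
\begin{equation}\label{near}
\Big(\,\dashint_{B_r(x)}|\pi-\hat\pi_{x,r}|^p\,d\mu\Big)^{1/p}\le2\alpha_p(x,r).
\end{equation}
Let $P_k(x)$ be the plane through $c_{x,r_k/10}$ parallel to the range of $\hat\pi_{x,\lambda r_k}$.

Fix $x$ and $k$. Put $\pi^*=\hat\pi_{x,300\lambda r_k}$, and let $P^*$ be the plane through $c_{x,300r_k}$ parallel to the range of $\pi^*$. A unit vector $v$ in the kernel of $\pi^*$ satisfies $|\pi(z)v|\le|\pi(z)-\pi^*|$. Applying \eqref{P} to an orthonormal basis of this kernel, we get
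\[
\dashint_{B_{300r_k}(x)}d(z,P^*)\,d\mu(z)\le Cr_ka_k(x).
\]
Let $y$ and $l$ be as in the statement. Jensen's inequality and doubling give $d(c_{y,r_l/10},P^*)\le Cr_ka_k(x)$. Next, average the inequality
\[
|\hat\pi_{y,\lambda r_l}-\pi^*|\le|\hat\pi_{y,\lambda r_l}-\pi(z)|+|\pi(z)-\pi^*|
\]
over $z\in B_{\lambda r_l}(y)$. By \eqref{near}, \eqref{mono} and doubling, the result is at most $Ca_k(x)$. The ratios of the radii compared here do not depend on $\lambda$. Thus $D_{x,r_k}(P_l(y),P^*)\le Ca_k(x)$, and the triangle inequality gives \eqref{compare}.
\end{proof}

We need the following rescaled special case of the theorems of David and Toro.

\begin{theorem}[see \cite{DT}, Theorems 2.15 and 2.23]\label{DT}
For $k\ge0$ and $j\in J_k$, let $P_{jk}$ be an $n$-plane through a point $x_{jk}$. Suppose that $J_0$ has one element, and call its plane $\Sigma_0$. Suppose that $|x_{ik}-x_{jk}|\ge r_k$ for $i\ne j$, that each $x_{j,k+1}$ lies in some $B_{2r_k}(x_{ik})$, and that
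\begin{align*}
d_{x_{jk},100r_k}(P_{ik},P_{jk})&\le\epsilon&&\text{if }|x_{ik}-x_{jk}|\le100r_k,\\
d_{x_{ik},20r_k}(P_{ik},P_{j,k+1})&\le\epsilon&&\text{if }|x_{ik}-x_{j,k+1}|\le2r_k,
\end{align*}
where $\epsilon\le\epsilon_1(n,d)$. For $k\ge1$ and $y\in\R^{n+d}$, let
\[
\epsilon_k^*(y)=\sup\big\{d_{x_{il},100r_l}(P_{jk},P_{il}):\ l\in\{k-1,k\},\ |y-x_{jk}|\le25r_k,\ |y-x_{il}|\le25r_l\big\},
\]
with $\sup\emptyset=0$, and suppose that $\sum_k\epsilon_k^*(y)^2\le N'$ for all $y$. Then there is a $K(n,d,N')$-bi-Lipschitz bijection $g$ of $\R^{n+d}$ that satisfies \eqref{concl} with $C_0=C_0(n,d)$, and such that $g(\Sigma_0)$ contains every limit of points $x_{jk}$ with $k\to\infty$.
\end{theorem}

The sum in \cite[(2.24)]{DT} uses the radii $10r_k$ and $11r_l$, and it is evaluated along a sequence whose $k$th term is within $12r_k$ of its limit (see \cite[(4.4)]{DT}). It is therefore bounded by the sum above.

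\begin{lemma}\label{param}
Let $F\ne\emptyset$ have diameter at most $r_0$. For $x\in F$ and $k\ge0$, let $\tilde P_k(x)$ be an $n$-plane with $d(x,\tilde P_k(x))\le r_k/10$, and put
\[
e_k(x)=D_{x,r_k}(\tilde P_k(x),\tilde P_{k+1}(x))+\sup_{y\in F\cap\bar B_{200r_k}(x)}D_{x,r_k}(\tilde P_k(x),\tilde P_k(y)).
\]
Suppose that $e_k(x)\le\epsilon\le\epsilon_2(n,d)$ for all $k$ and $\sum_ke_k(x)^2\le N'$, for every $x\in F$. Then $F\subset g(\Sigma_0)$ for an $n$-plane $\Sigma_0$ and a $K(n,d,N')$-bi-Lipschitz bijection $g$ satisfying \eqref{concl} with $C_0=C_0(n,d)$.
\end{lemma}

\begin{proof}
Take a maximal $\frac54r_k$-separated set $\{\tilde x_{jk}\}$ in $F$. Let $P_{jk}=\tilde P_k(\tilde x_{jk})$, and let $x_{jk}$ be the projection of $\tilde x_{jk}$ onto $P_{jk}$. Since $|x_{jk}-\tilde x_{jk}|\le r_k/10$, these points satisfy the requirements of Theorem \ref{DT}, and every point of $F$ is one of their limits. By \eqref{planes}, the two conditions on the planes hold with $C\epsilon$; for the second, compare both planes with $\tilde P_k(\tilde x_{j,k+1})$.

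If $\epsilon^*_{k_0}(y)\ne0$, there is $z\in F$ with $|z-y|\le26r_{k_0}$. For $k\le k_0$, the points $\tilde x_{jk}$ and $\tilde x_{il}$ involved in $\epsilon_k^*(y)$ are within $52r_k$ and $52r_l$ of $z$, respectively. Hence $\epsilon_k^*(y)\le C(e_{k-1}(z)+e_k(z))$. All partial sums of $\sum_k\epsilon_k^*(y)^2$ are thus at most $CN'$, and Theorem \ref{DT} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (ii), with $\theta_0=r_0/2$, follows from \eqref{sum} and Lemmas \ref{choose} and \ref{param}.

For part (i), we first cut $E$ into $C(n,d,\lambda)$ pieces, so we may assume that $\diam E\le r_0$. Let $\mathcal G$ be the manifold of orthogonal projections of rank $n$. It is compact and connected, and its geodesic distance $\varrho$ is comparable to the Frobenius distance. Fix a small $\eta>0$, then an integer $T$ with $T\eta\ge2\diam_\varrho\mathcal G$ and $10^{-T}\le\eta$, and then $\epsilon>0$ much smaller than $\eta$. For $x\in E$, call $(x,k)$ \emph{calm} if $a_l(x)\le\epsilon$ for all $l\ge0$ with $|l-k|\le T$.

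\smallskip
\emph{Step 1: planes that turn slowly.} Let $\mathcal D_k$ consist of the half-open cubes of the standard grid of side $r_k/(n+d)$ that meet $E$. Let $Q_k(x)\in\mathcal D_k$ be the cube containing $x$. For $Q\in\mathcal D_k$ choose $x_Q\in Q\cap E$, and put $\pi_Q=\pi_{P_k(x_Q)}$.

We define $\pi'_Q\in\mathcal G$ recursively. For $Q\in\mathcal D_0$ let $\pi'_Q=\pi_Q$. If $Q$ has parent $\hat Q$, start at $\pi'_{\hat Q}$ and follow a shortest geodesic toward $\pi_Q$, stopping on arrival or after length $\eta$, whichever comes first. The endpoint is $\pi'_Q$. Let $P'_k(x)$ be the plane through $x$ parallel to the range of $\pi'_{Q_k(x)}$. Then
\begin{equation}\label{slow}
D_{x,r_k}(P'_k(x),P'_{k+1}(x))\le\eta.
\end{equation}

Put $b_l=\varrho(\pi'_{Q_l(x)},\pi_{Q_l(x)})$, so that $b_0=0$. If $a_l(x)\le\epsilon$, then \eqref{compare} gives $\varrho(\pi_{Q_l(x)},\pi_{Q_{l+1}(x)})\le\eta/2$, and so $b_{l+1}\le\max\{b_l-\eta/2,0\}$. Hence $b_k=0$ when $(x,k)$ is calm. In that case we also have
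\[
d(x,P_k(x))\le C\sum_{l=k}^{k+T-1}r_la_l(x)+r_{k+T}\le C\eta r_k.
\]
Define $\tilde P_k(x)=P_k(x)$ if $(x,k)$ is calm, and $\tilde P_k(x)=P'_k(x)$ otherwise. By the last two facts and \eqref{compare}, in both cases
\begin{equation}\label{close}
D_{x,r_k}(\tilde P_k(x),P'_k(x))\le C\eta.
\end{equation}

\emph{Step 2: splitting $E$.} For $k\ge0$, mark $Q\in\mathcal D_{k+T}$ if $d(z,Q)\le200r_k$ for some $z\in E$ such that $(z,k)$ is not calm. If $k>T$ and $Q_{k+T}(x)$ is marked, then \eqref{mono} gives $a_{k-T-1}(x)\ge c(T)\epsilon$. By \eqref{sum}, each point of $E$ lies in at most $m$ marked cubes, where $m=m(n,d,C_D,C_P,N)$.

Call two distinct marked cubes of $\mathcal D_{k+T}$ \emph{neighbors} if their distance is at most $200r_k$. A cube has at most $\Delta=\Delta(n,d,T)$ neighbors. Color the marked cubes one at a time, larger cubes first. Give $Q$ a color that has not yet been given to any marked cube containing a neighbor of $Q$. This needs at most $\Delta m+1$ colors. The \emph{label} of $x\in E$ is the list of colors of the marked cubes that contain $x$, in order of decreasing size. There are at most $(\Delta m+2)^m$ labels.

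Points $x\in Q$ and $y\in Q'$ of neighboring cubes have different labels. Indeed, let $Q$ be the $i$th marked cube of $x$ and $Q'$ the $i'$th marked cube of $y$. By symmetry we may assume that either $i<i'$, or $i=i'$ and $Q$ was colored after $Q'$. Then the $i$th marked cube of $y$ contains $Q'$ and was colored before $Q$. So the $i$th entries of the two labels differ.

\smallskip
\emph{Step 3: parameterizing the pieces.} Let $F$ be the set of points with a given label, and define $e_k$ as in Lemma \ref{param}. Let $x,y\in F$ and $|x-y|\le200r_k$. If $(x,k)$ and $(y,k)$ are both calm, \eqref{compare} gives $D_{x,r_k}(\tilde P_k(x),\tilde P_k(y))\le C\eta$. Otherwise $Q_{k+T}(x)$ and $Q_{k+T}(y)$ are both marked, and by Step 2 they are equal. Then $P'_k(x)$ and $P'_k(y)$ are parallel and $|x-y|\le\eta r_k$, so \eqref{close} gives the same bound. Together with \eqref{slow} and \eqref{close}, this shows that $e_k(x)\le C\eta$. We choose $\eta$ so that $C\eta\le\epsilon_2$.

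If neither $Q_{k+T}(x)$ nor $Q_{k+T+1}(x)$ is marked, all the planes in the definition of $e_k(x)$ are those of Lemma \ref{choose}, and $e_k(x)\le Ca_k(x)$. Thus $\sum_ke_k(x)^2\le C(N+m)$, and Lemma \ref{param} applies to $F$.
\end{proof}

To recover Theorem \ref{Merhej}, take $p=2$, $N=1$ and $E=M\cap B_1(0)$. Ahlfors regularity gives \eqref{D}, and \eqref{small} and \eqref{onescale} give the smallness required in part (ii).

\section{A small set that detects stretching}\label{carpet}

From now on $n\ge2$. In this section balls lie in $\R^n$, the number $L\ge1$ is fixed, constants depend on $n$ and $L$, and $\kappa>0$ is small in terms of $n$ and $L$.

\begin{proposition}\label{detect}
There are an open set $Z\subset\R^n$ and a number $0<\sigma<\kappa^3$, with
\begin{equation}\label{size}
|Z\cap Q_0|\le\kappa,\qquad\log\frac1\sigma\le C\Big(\log\frac1\kappa\Big)^3\log\log\frac1\kappa,
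\end{equation}
for which the following holds. Let $B=B_{10\kappa^2}(x)$, and let $\psi:B\to\R^n$ be an $L$-Lipschitz map such that
\begin{equation}\label{onto}
\bar B_r(\psi(z))\subset\psi(\bar B_{Lr}(z))\qquad\text{whenever }r\ge\sigma\text{ and }\bar B_{Lr}(z)\subset B.
\end{equation}
If $\kappa^2\le|x-y|\le2\kappa^2$ and $\st_\psi(x,y)\ge\Lambda\ge1/L$, then there are $x',y'\in B_{4\kappa^2}(x)$ with $\st_\psi(x',y')\ge e^{-\kappa}\Lambda$ and
\begin{equation}\label{inZ}
|x'-y'|\ge\sigma,\qquad B_{2L|x'-y'|}(\psi(x'))\subset Z.
\end{equation}
\end{proposition}

Here is the idea. If the stretch on a segment is within a factor $e^\zeta$ of the largest stretch nearby, then its image stays in a tube of relative width about $\sqrt\zeta$. Across such tubes we place walls of relative thickness $1/m$, with regularly spaced gaps. Bending the segment so that its image passes through a gap increases its length by a proportion of order $\zeta/m^2$, while the walls occupy a proportion of order $1/m$ of the volume. For large $m$ we can therefore remove almost all of the volume at a small total cost.

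We start with the parameters. Let $T=\lceil(n+2)\log(1/\kappa)\rceil$, let $m$ be the least power of $3$ with $m\ge5000L^4T$, and put
\[
I=3mT,\qquad\eta=m^{-I},\qquad R_j=\kappa^2\eta^{4j}.
\]
Define $t_0=\kappa$, $\zeta_j=\min\{t_j/2,1/10\}$ and $t_{j+1}=t_j+\zeta_j$. Let $J$ be the first index with $t_J>1+2\log L$, and let $\sigma=R_J$. Then $J\le CT$ and $\log(1/\eta)\le CT^2\log T$, which gives the second bound in \eqref{size}. We will use without comment that $m\eta\le\kappa^{10}$ and $\zeta_j\ge\kappa/2$.

Let $\mathcal N$ be a $\kappa$-dense subset of the unit sphere with at most $(3/\kappa)^n$ elements. For each $v\in\mathcal N$ choose a unit vector $v'\perp v$. Given $0\le j<J$ and $v\in\mathcal N$, write
\[
\zeta=\zeta_j,\qquad\tau=\sqrt\zeta,\qquad\ell_i=\eta R_jm^{-i}\quad(0\le i\le2I).
\]
For $0\le i<I$, let $H_i$ be the set of $y\in\R^n$ such that
\begin{equation}\label{holes}
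\Big\{\frac{\langle y,v\rangle}{\ell_i}\Big\}\in\Big[\frac{m-1}{2m},\frac{m+1}{2m}\Big)\qquad\text{and}\qquad\Big\{\frac{\langle y,v'\rangle}{40\tau\ell_{i+1}}\Big\}\in\Big[\frac13,\frac23\Big),
\end{equation}
where the braces denote fractional parts. Let $F_{j,v}=\R^n\setminus\bigcup_{i<I}H_i$, let $Z_{j,v}$ be its open $\tau\ell_{I+1}$-neighborhood, and put $Z=\bigcup_{j,v}Z_{j,v}$.

The conditions \eqref{holes} concern digit $i+1$ of $\langle y,v\rangle/\ell_0$ and digit $i+2$ of $\langle y,v'\rangle/(40\tau\ell_0)$ in base $m$. Over a period, the sets $H_i$ are therefore independent, each with density $1/(3m)$. So $F_{j,v}$ has density $(1-\frac1{3m})^I\le e^{-T}$. In the coordinates along $v$ and $v'$, it is a union of grid cells of size $\ell_I\times40\tau\ell_{I+1}$, and hence $Z_{j,v}$ has density at most $9e^{-T}$. As the periods are small,
\[
|Z\cap Q_0|\le18J(3/\kappa)^ne^{-T}\le\kappa.
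\]
This proves \eqref{size}.

\begin{lemma}\label{dichotomy}
Let $\psi:B\to\R^n$ be $L$-Lipschitz and satisfy \eqref{onto}, and let $0\le j<J$. Suppose that $R_j\le|a-b|\le2R_j$, that $B'=B_{3R_j}(a)\subset B$, and that $\st_\psi(a,b)\ge\Lambda\ge1/L$. Then there are $x',y'\in B'$ for which one of the following holds:
\begin{enumerate}[(A)]
\item $R_{j+1}\le|x'-y'|\le2R_{j+1}$ and $\st_\psi(x',y')\ge e^{\zeta_j}\Lambda$;
\item \eqref{inZ} holds and $\st_\psi(x',y')\ge e^{-2\zeta_j}\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $\Lambda\le L$. Assume that no pair satisfies (A). A segment of length at least $R_{j+1}$ can be cut into pieces with lengths in $[R_{j+1},2R_{j+1}]$, so
\begin{equation}\label{upper}
|\psi(z)-\psi(z')|\le e^\zeta\Lambda|z-z'|+LR_{j+1}\qquad\text{for }z,z'\in B'.
\end{equation}
Choose $v\in\mathcal N$ within $\kappa$ of the direction of $\psi(b)-\psi(a)$, and put $u=\langle\psi,v\rangle$ and $w=\langle\psi,v'\rangle$.

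\smallskip
\emph{Step 1: short paths have thin images.} Let $i\le2I$. Consider a path in $B'$ from $z_1$ to $z_2$, of length at most $e^{2\zeta}\ell_i/\Lambda$, with $u(z_2)-u(z_1)=\ell_i$. For any point $z$ on it, \eqref{upper} and $2LR_{j+1}\le\zeta\ell_{2I}$ give
\[
\big(\ell_i^2+|w(z)-w(z_1)|^2\big)^{1/2}\le|\psi(z)-\psi(z_1)|+|\psi(z_2)-\psi(z)|\le e^{4\zeta}\ell_i.
\]
Since $e^{8\zeta}-1\le16\zeta$ for $\zeta\le1/10$, we obtain
\begin{equation}\label{thin}
|w(z)-w(z_1)|\le4\tau\ell_i.
\end{equation}

\emph{Step 2: a sequence of segments.} For $0\le i\le2I$ we construct points $x_i,y_i$ with
\begin{equation}\label{ind}
u(x_i)\in\ell_i\mathbb Z,\qquad u(y_i)=u(x_i)+\ell_i,\qquad\Lambda|x_i-y_i|\le\Big(e^\zeta+\frac{i\zeta}{2I}\Big)\ell_i.
\end{equation}
The last quantity is at most $e^{2\zeta}\ell_i$. All points and paths in the construction stay within $C\ell_0$ of $[a,b]$, and hence in $B'$.

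We have $u(b)-u(a)\ge e^{-\zeta/2}\Lambda|a-b|$ and $\Lambda|a-b|/\ell_0\ge1/(L\eta)$. So $[u(a),u(b)]$ contains at least $e^{-\zeta}\Lambda|a-b|/\ell_0$ intervals of the grid $\ell_0\mathbb Z$. Cut $[a,b]$ at the first points where $u$ reaches their endpoints. The shortest of the corresponding segments gives $x_0,y_0$.

Suppose that $x_i,y_i$ are given and $i<2I$. Choose $z_0\in[x_i,y_i]$ with $u(z_0)=u(x_i)+\ell_i/2$. Its distance from each endpoint is at least $\ell_i/(2L)$. By \eqref{onto} with $r=20\tau\ell_{i+1}\ge\sigma$, there is a point $z_i^*$ with
\[
u(z_i^*)=u(z_0),\qquad w(z_i^*)\in40\tau\ell_{i+1}\mathbb Z,\qquad|z_i^*-z_0|\le20L\tau\ell_{i+1}.
\]
Let $\gamma_i=[x_i,z_i^*]\cup[z_i^*,y_i]$. Apply the inequality
\[
|X+Y|\le|X|+\frac{\langle X,Y\rangle}{|X|}+\frac{|Y|^2}{2|X|}
\]
with $Y=z_i^*-z_0$, once for $X=z_0-x_i$ and once for $X=z_0-y_i$. The linear terms cancel in the sum, and so
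\[
\Lambda\big(\operatorname{length}(\gamma_i)-|x_i-y_i|\big)\le\frac{800L^4\zeta}{m^2}\,\ell_i\le\frac\zeta{2I}\,\ell_i.
\]
Cut $\gamma_i$ into $m$ consecutive arcs at points where $u=u(x_i)+k\ell_{i+1}$, $0<k<m$. Take the cuts with $k<m/2$ on the first segment and the others on the second, so that the middle arc contains $z_i^*$. Let $x_{i+1},y_{i+1}$ be the endpoints of a shortest arc. Its length is at most $\operatorname{length}(\gamma_i)/m$, so \eqref{ind} holds for $i+1$.

\smallskip
\emph{Step 3: the last segment satisfies (B).} Let $x'=x_{2I}$ and $y'=y_{2I}$, and fix $i<I$. By construction, $u(x')\in[u(x_{i+1}),u(y_{i+1}))$. Hence $\psi(x')$ fails the first condition in \eqref{holes} unless the middle arc of $\gamma_i$ was chosen. In that case, apply \eqref{thin} to this arc and to the paths $\gamma_l$ with $l>i$, to get
\[
|w(x')-w(z_i^*)|\le4\tau\ell_{i+1}+4\tau\sum_{l>i}\ell_l\le10\tau\ell_{i+1}.
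\]
Then $w(x')/(40\tau\ell_{i+1})$ is within $1/4$ of an integer, and the second condition fails. Thus $\psi(x')\in F_{j,v}$.

By \eqref{ind}, $\st_\psi(x',y')\ge e^{-2\zeta}\Lambda$ and $\sigma\le\ell_{2I}/L\le|x'-y'|\le2L\ell_{2I}$. Since $4L^2\ell_{2I}\le\tau\ell_{I+1}$, we obtain \eqref{inZ}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{detect}]
Put $\Lambda_j=e^{t_j-\kappa}\Lambda$. Apply Lemma \ref{dichotomy} to the pair $x,y$ with $j=0$. Whenever (A) occurs at level $j$, apply the lemma to the new pair at level $j+1$, with $\Lambda_{j+1}=e^{\zeta_j}\Lambda_j$. All the balls $B'$ lie in $B_{4\kappa^2}(x)$. Since $\Lambda_J>L$, alternative (A) cannot occur $J$ times. So (B) occurs at some level $j<J$, and it gives a pair with stretch at least $e^{-2\zeta_j}\Lambda_j\ge e^{-\kappa}\Lambda$.
\end{proof}

\section{Chord-arc surfaces with small constant and large distortion}\label{blocks}

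To prove Theorem \ref{Q7}, we cover the set $Z$ with tiny pyramids of slope $\epsilon$ and repeat the construction on their faces. Because $Z$ is small, the mean oscillation of the normal remains of order $\epsilon$. Because $Z$ detects stretching, each generation forces a parameterization to stretch more.

Fix $L\ge1$, and let $\epsilon$ be small in terms of $n$ and $L$. Take $Z$ and $\sigma$ from Proposition \ref{detect}, with $3L$ in place of $L$, where
\[
\kappa=\epsilon^3,\qquad\text{and put}\qquad t=\sigma^2,\qquad\rho=\sigma^4.
\]
Let $\Pi:\R^{n+1}\to\R^n$ be the orthogonal projection.

Let $\varphi$ be the convolution of $(\frac12-2\kappa-\max_i|y_i|)_+$ with a radial mollifier supported in $B_\kappa(0)$. It is supported in $Q(\kappa)$, and $0\le\varphi\le\frac12$, $|\nabla\varphi|\le1$, $|\nabla^2\varphi|\le C(n)/\kappa$. It is affine, with gradient $\mp e_q$, on each of the $2n$ disjoint polytopes
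\[
\Omega_q^\pm=\big\{y:\ \max_{i\ne q}|y_i|+2\kappa\le\pm y_q\le\tfrac12-3\kappa\big\}.
\]
Let $\mathcal Q$ be the family of cubes $y_Q+tQ_0$, with $y_Q\in t\mathbb Z^n$, that lie in $Z\cap Q(\kappa)$. Put $h(y)=\epsilon t\varphi((y-y_Q)/t)$ on each $Q\in\mathcal Q$, and $h=0$ elsewhere. Let $M_1$ be the graph of $h$. Its parts above the sets $y_Q+t\Omega_q^\pm$ will be called \emph{faces}.

Tile the hyperplane of each face by $n$-cubes of side $\rho$. Keep the tiles that lie in the face at distance at least $\rho$ from its relative boundary. Write the kept tiles as $S_i(Q_0)$, where $S_i$ is a similarity of $\R^{n+1}$ of ratio $\rho$ that takes the direction $e_{n+1}$ to the upward unit normal $\nu_i$ of the face. By \eqref{size}, their total area is at most $\frac12$. Put
\[
W=Q(\kappa)\times[-\sigma,\sigma],\qquad U=\operatorname{int}Q_0\times(-\kappa,\kappa).
\]
Each box $S_i(U)$ projects into the projection of its face. Hence these boxes are disjoint, lie in $W$, and meet $M_1$ only in $S_i(\operatorname{int}Q_0)$.

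Fix a smooth function $0\le\chi\le1$ supported in $(-1,1)$ with $\chi(0)=1$. The map $\Phi(y,s)=(y,s+h(y)\chi(s/\sigma))$ is a diffeomorphism of $\R^{n+1}$ that takes $\R^n$ to $M_1$. Define
\[
\Psi_0=\mathrm{id},\qquad\Psi_{k+1}=\tilde\Psi_k\circ\Phi,\qquad M_k=\Psi_k(\R^n),\qquad\Gamma_k=\Psi_k(Q_0),
\]
where $\tilde\Psi_k$ equals $S_i\Psi_kS_i^{-1}$ on each $S_i(U)$ and is the identity elsewhere. Each $\Psi_k$ is a diffeomorphism that is the identity outside $W$. The surface $M_{k+1}$ agrees with $S_i(M_k)$ in $S_i(U)$, and with $M_1$ outside $\bigcup_iS_i(W)$. We call $\Gamma_k$ a \emph{block of slope $\epsilon$}.

Fix $1\le p<\infty$. If $\nu$ is the continuous unit normal to $M_k$ that equals $e_{n+1}$ outside $W$, then
\begin{equation}\label{block}
|\Psi_k(z)-z|\le\epsilon t,\qquad1\le\Hn(\Gamma_k)\le2,\qquad\|\nu-e_{n+1}\|_{L^p(\Gamma_k)}\le C(p)\epsilon.
\end{equation}
Indeed, the largest displacement, the excess area $\Hn(\Gamma_k)-1\ge0$ and the $L^p$ norm all vanish for $k=0$. They obey the respective recursions $X_{k+1}\le\rho X_k+\epsilon t/2$, $X_{k+1}\le X_k/2+\epsilon$ and $X_{k+1}\le2^{-1/p}X_k+2\epsilon$.

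We first show that the surfaces $M_k$ are flat, uniformly in $k$.

\begin{definition}
Let $C_1=C_1(n,p)$ be the constant produced by the next lemma. A ball $B_r(x)$ centered on an oriented hypersurface $X$ with unit normal $\nu$ is \emph{$\beta$-good} if
\begin{enumerate}[(a)]
\item $C_1^{-1}r^n\le\Hn(X\cap B_r(x))\le C_1r^n$;
\item $X\cap B_r(x)$ is contractible in $X\cap B_{2r}(x)$;
\item for some unit vector $e$, we have $\int_{X\cap B_r(x)}|\nu-e|^p\,d\Hn\le C_1\beta^pr^n$ and $d_{x,r}(X,x+e^\perp)\le C_1\beta$.
\end{enumerate}
\end{definition}

This property is invariant under similarities and depends only on $X\cap B_{2r}(x)$.

Suppose that a hypersurface contains a cube $S(Q_0)$, where $S$ is a similarity, and meets $S(U)$ only in this cube. \emph{Grafting} $\Gamma_k$ onto the cube means applying $S\Psi_kS^{-1}$, which replaces the cube by $S(\Gamma_k)$. When several blocks are grafted, we require their boxes $S(U)$ to be disjoint.

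\begin{lemma}\label{graft}
Let $\beta\le\frac1{100}$, and let $\Sigma$ be the graph of a $3\beta$-Lipschitz function over a hyperplane. Let $X$ be obtained from $\Sigma$ by grafting blocks of slope at most $\beta$ onto a locally finite, possibly empty, family of cubes of diameter at most $r/10$. Then every ball of radius $r$ centered on $X$ is $\beta$-good.
\end{lemma}

\begin{proof}
The grafting map $\Psi:\Sigma\to X$ is a homeomorphism that moves points by at most $\beta r$. Let $x=\Psi(x_0)$. The cubes whose images meet $B_r(x)$ lie in $B_{2r}(x_0)$, and the cubes that meet $B_{r/2}(x_0)$ have images in $B_r(x)$. Summing \eqref{block} over these cubes gives (a) and the first half of (c), with $e$ normal to the hyperplane. The displacement bound gives the second half of (c). Finally, the part of $\Sigma$ above the disk of radius $1.1r$ around the projection of $x_0$ is contractible. Its image contains $X\cap B_r(x)$ and lies in $B_{2r}(x)$, which gives (b).
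\end{proof}

\begin{lemma}\label{good}
For $k\ge1$, every ball of radius $r$ centered on $M_k$ is $\min\{\epsilon,r\rho^{-k}\}$-good.
\end{lemma}

\begin{proof}
The surface $M_1$ is an $\epsilon$-Lipschitz graph, and $|\nabla^2h|\le C(n)/(\kappa t)$, which is much smaller than $1/\rho$. So if $x\in M_1$ and $r/\rho\le\epsilon$, then $M_1$ agrees in $B_{2r}(x)$ with an $(r/\rho)$-Lipschitz graph over its tangent plane at $x$. Lemma \ref{graft} now gives the case $k=1$.

The normal to $M_2$ is within $2\epsilon$ of $e_{n+1}$. Hence $\Pi:M_2\to\R^n$ is a proper local diffeomorphism, and so a diffeomorphism. Thus $M_2$ is a $3\epsilon$-Lipschitz graph. For $k\ge2$, we get $M_k$ from $M_2$ by grafting $\Gamma_{k-2}$ onto the cubes $S_iS_j(Q_0)$, so Lemma \ref{graft} settles the radii $r\ge10n\rho^2$. If $r<10n\rho^2$, then $B_{2r}(x)$ either misses every $S_i(W)$ or lies in one $S_i(U)$, because $W$ is at distance at least $\kappa/2$ from the complement of $U$. In the first case we use the result for $M_1$. In the second we use the result for $M_{k-1}$ with radius $r/\rho$.
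\end{proof}

We turn to the distortion. Until the end of Proposition \ref{noembed}, constants depend on $n$ and $L$. Let $F:\Gamma_k\to\R^n$ be $L$-bi-Lipschitz. Then, for $s>0$,
\begin{equation}\label{domain}
B_{s/L}(F(a))\subset F(\Gamma_k)\qquad\text{if }a\in\Gamma_k\text{ and }\Pi a\in Q(s).
\end{equation}
This holds because $F(\Gamma_k)$ is compact, $F(\Gamma_k\setminus\partial Q_0)$ is open by invariance of domain, and the ball misses $F(\partial Q_0)$. Also $\Pi(\Gamma_k)\supset Q_0$, since $\Pi\Psi_k$ is the identity on $\partial Q_0$.

Call a pair $x,y\in F(\Gamma_k)$ \emph{admissible} for $F$ if $\kappa^2\le|x-y|\le2\kappa^2$ and $\Pi F^{-1}(x)\in Q(4\kappa)$. By its stretch we mean $\st_{F^{-1}}(x,y)$. Admissible pairs exist by \eqref{domain}.

\begin{lemma}\label{gain}
There is $c_1=c_1(n,L)>0$ with the following property. Let $F:\Gamma_{k+1}\to\R^n$ be $L$-bi-Lipschitz, with an admissible pair of stretch $\Lambda$. Then one of the $L$-bi-Lipschitz maps $F_i=\rho^{-1}F\circ S_i:\Gamma_k\to\R^n$ has an admissible pair of stretch at least $(\Lambda^2+c_1\epsilon^2)^{1/2}$.
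\end{lemma}

\begin{proof}
\emph{Step 1: moving to the pyramids.} Let $x,y$ be the given pair, and put $G=F^{-1}$ and $\psi=\Pi G$. By \eqref{domain}, these maps are defined on $B=B_{10\kappa^2}(x)$. Moreover $\psi(B)\subset Q(3\kappa)$ and $|\psi-G|\le t$.

Let $r\ge\sigma$ and $\bar B_{3Lr}(z)\subset B$. Every point of $\bar B_r(\psi(z))$ lies in $Q_0$, so it equals $\Pi a$ for some $a\in\Gamma_{k+1}$. Then $|F(a)-z|\le L(r+2t)\le3Lr$. Thus \eqref{onto} holds with $3L$. Also $\st_\psi(x,y)\ge\Lambda-\kappa\ge1/(3L)$. Proposition \ref{detect} gives $x',y'\in B_{4\kappa^2}(x)$ with
\begin{equation}\label{found}
\ell:=|x'-y'|\ge\sigma,\qquad\st_G(x',y')\ge\Lambda-C\kappa,\qquad B_{6L\ell}(\psi(x'))\subset Z.
\end{equation}

\emph{Step 2: a random short segment.} Choose an integer $m$ such that $b=(y'-x')/m$ has length in $[\rho\kappa^2,2\rho\kappa^2]$, and let $R=10nLt$. Choose $j$ uniformly in $\{0,\dots,m-1\}$ and, independently, $\xi$ uniformly in $B_R(0)\subset\R^n$. Put
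\[
X=x'+jb+\xi,\qquad V=\frac{G(X+b)-G(X)}{|b|}.
\]
The sum over $j$ telescopes, so the mean of $V$ is $\bar V=\ell^{-1}\,\mathbb E[G(y'+\xi)-G(x'+\xi)]$. Since $R/\ell\le C\sigma$,
\begin{equation}\label{mean}
|\bar V|\ge\Lambda-C\kappa,\qquad|\langle\bar V,e_{n+1}\rangle|\le2t/\ell\le\kappa.
\end{equation}
Choose $q\le n$ with $|\langle\bar V,e_q\rangle|\ge c$. The faces above the sets $y_Q+t\Omega_q^+$ have normal $\nu^*=(\epsilon e_q+e_{n+1})/\sqrt{1+\epsilon^2}$, and \eqref{mean} gives
\begin{equation}\label{tilt}
|\langle\bar V,\nu^*\rangle|\ge c\epsilon.
\end{equation}

\emph{Step 3: where the segment lands.} Consider the homeomorphism $f=F\Psi_{k+1}:Q_0\to F(\Gamma_{k+1})$. The point $\Psi_{k+1}(a)$ is within $\rho t\le\kappa\rho$ of $(a,h(a))$, so
\begin{equation}\label{coarse}
|f(a)-f(a')|\le2L(|a-a'|+\kappa\rho),\qquad|a-a'|\le L|f(a)-f(a')|+2\kappa\rho.
\end{equation}
Let $Y=\bigcup_i\Pi S_i(Q(5\kappa))$. For $Q\in\mathcal Q$, the set $Q\setminus Y$ is covered by the $C\kappa t$-neighborhoods of $C$ hyperplanes and by at most $C(t/\rho)^n$ sets $\Pi S_i(Q_0\setminus Q(5\kappa))$. It can therefore be covered by $C\kappa t^n(\kappa\rho)^{-n}$ sets of diameter $\kappa\rho$. By \eqref{coarse},
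\[
|f(Q\setminus Y)|\le C\kappa t^n.
\]
For $z\in[x',y']$, the set $f^{-1}(B_R(z))$ lies within $Ct$ of $\psi(z)$. It meets at most $C$ cubes of the grid of side $t$, and they all belong to $\mathcal Q$ by \eqref{found}. Hence the event $\mathcal A=\{f^{-1}(X)\in Y\}$ has probability at least $1-C\kappa$.

For the same $z$, let $Q\in\mathcal Q$ contain $f^{-1}(z)$. The set $y_Q+t\Omega_q^+$ contains $B_{t/10}(a)$, where $a=y_Q+\frac3{10}te_q$. By \eqref{coarse}, the ball $B_{t/(20L)}(f(a))$ lies in $B_R(z)$, and its preimage lies in $B_{t/10}(a)$. So, with probability at least $c$, the event $\mathcal A$ occurs and $f^{-1}(X)$ lies below a face with normal $\nu^*$.

\smallskip
\emph{Step 4: the gain.} On $\mathcal A$ we have $G(X)=S_i\Psi_k(a)$ for some $i$ and some $a\in Q(5\kappa)$. Then $\Pi\Psi_k(a)\in Q(4\kappa)$. By \eqref{domain}, the pair $X/\rho,\,(X+b)/\rho$ is admissible for $F_i$, and its stretch is $|V|$. Both $G(X)$ and $G(X+b)$ lie in $S_i(\Gamma_k)$, so
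\[
|\langle V,\nu_i\rangle|\le2\rho t/|b|\le\kappa.
\]
By \eqref{tilt} and Step 3, it follows that $|V-\bar V|\ge c\epsilon$ with probability at least $c$. Since $|V|\le L$ always,
\[
\mathbb E\big[|V|^2\mathbf 1_{\mathcal A}\big]\ge|\bar V|^2+\mathbb E|V-\bar V|^2-C\kappa\ge\Lambda^2+c\epsilon^2-C\epsilon^3.
\]
For small $\epsilon$, some outcome in $\mathcal A$ therefore has $|V|^2\ge\Lambda^2+c\epsilon^2/2$.
\end{proof}

\begin{proposition}\label{noembed}
If $k=\lceil L^2/(c_1\epsilon^2)\rceil$, there is no $L$-bi-Lipschitz map from $\Gamma_k$ into $\R^n$.
\end{proposition}

\begin{proof}
Otherwise, $k$ applications of Lemma \ref{gain} give an $L$-bi-Lipschitz map on $\Gamma_0$ with an admissible pair of stretch greater than $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Q7}]
Take $p=1$. In a $\beta$-good ball we have $|\nu_{x,r}-e|\le C(n)\beta$, so \eqref{cassc} holds there with $C(n)\beta$ in place of $\gamma$. Fix $\beta\le\frac1{100}$ with $C(n)\beta\le\gamma$. For small $\epsilon\le\beta$, Lemma \ref{good} and Proposition \ref{noembed} show that $M_k$ has the properties in the first assertion.

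For the second assertion, graft onto each cube $100nje_1+Q_0\subset\R^n$, $j\ge1$, a block of slope at most $\beta$ that has no $j$-bi-Lipschitz embedding in $\R^n$. If $B_{2r}(x)$ meets at most one of their boxes, then $B_r(x)$ is $\beta$-good by Lemma \ref{good}. Otherwise $r\ge10\sqrt n$, and Lemma \ref{graft} applies.
\end{proof}

\section{The exponent 2 in Theorem \ref{main} is optimal}\label{opt}

We prove Theorem \ref{sharp} by inserting smaller and smaller blocks near a dense set of points. It is enough to treat $d=1$ and small $\delta$. The count of scales in \eqref{size} enters through the next lemma. We will use that $\omega(r)\ge c\sqrt r$ and $\omega(2r)\le C\omega(r)$.

\begin{lemma}\label{scales}
Fix $L$ and $\delta$, and let $k$ be as in Proposition \ref{noembed}. If $\epsilon$ is small enough, then $\min\{\epsilon,r\rho^{-k-1}\}\le\delta\omega(r)$ for $0<r\le1$.
\end{lemma}

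\begin{proof}
Let $r_*=\rho^{2k+4}$. For $r\le r_*$ we have $r\rho^{-k-1}\le\rho\sqrt r\le\delta\omega(r)$. By \eqref{size},
\[
|\log r_*|\le C(n,L)\,\epsilon^{-2}\Big(\log\frac1\epsilon\Big)^3\log\log\frac1\epsilon.
\]
Hence, for $r\ge r_*$,
\[
\omega(r)\ge\omega(r_*)\ge c(n,L)\,\epsilon\,\Big(\frac{\log(1/\epsilon)}{\log\log(1/\epsilon)}\Big)^{1/2}\ge\frac\epsilon\delta.\qedhere
\]
\end{proof}

\begin{lemma}\label{insert}
Let $X\subset\R^{n+1}$ be a smooth properly embedded hypersurface that equals $\R^n$ outside a compact set. There is $r_X\in(0,1]$ with the following property. For all $z\in X$, $0<s\le r_X$ and $L\ge1$, there is a diffeomorphism $\Theta$ of $\R^{n+1}$, equal to the identity outside $B_s(z)$, such that
\begin{enumerate}[(i)]
\item some finite subset of $\Theta(X)\cap B_s(z)$ has no $L$-bi-Lipschitz embedding in $\R^n$;
\item every ball of radius $r\le r_X$ centered on $\Theta(X)$ is $\delta\omega(r)$-good.
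\end{enumerate}
\end{lemma}

\begin{proof}
Near $z$, write $X$ as the graph of a function $u$ over its tangent plane, with $z$ as the origin. Multiply $u$ by a cutoff that is $0$ for $|y|\le s/4$ and $1$ for $|y|\ge s/2$. This moves the graph by $O(s^2)$, so it is realized by a diffeomorphism supported in $B_s(z)$. Call the new surface $X'$. Since $u$ and $\nabla u$ vanish at the origin, the second derivatives remain bounded independently of $z$ and $s$. So there is $A=A(X)$ such that, for $r_X$ small, $X'$ agrees with an $Ar$-Lipschitz graph in each ball $B_{10r}(x)$ with $x\in X'$ and $r\le r_X$. Decrease $r_X$ so that $Ar\le\delta\omega(r)$ for $r\le r_X$.

Now graft the block of Proposition \ref{noembed} onto a cube of side $s'=s/(10^4n)$ centered at $z$ in the flat part of $X'$. Choose its slope $\epsilon$ so small that Lemma \ref{scales} holds, $\rho\le s'$, and $\epsilon\le\delta\omega(s/100)$. If every finite subset of the block had an $L$-bi-Lipschitz embedding in $\R^n$, a diagonal argument on a countable dense subset would give one for the whole block. This proves (i).

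If $B_{2r}(x)$ misses the box of the block, or if $r\ge s/100$, then (ii) follows from Lemma \ref{graft} with $\beta=\delta\omega(r)$. In the remaining case $B_{2r}(x)\subset B_{s/4}(z)$, where the surface is a copy of $M_k$ scaled by $s'$. Then (ii) follows from Lemmas \ref{good} and \ref{scales}.
\end{proof}

The Poincar\'e inequality will come from a theorem of Semmes.

\begin{theorem}[see \cite{Se3}, Theorem B.10, and \cite{HK}, Theorem 6.11]\label{Semmes}
Let $X$ be a complete metric space that is a connected orientable topological $n$-manifold, $n\ge2$. Suppose that every ball of radius $r<\diam X$ has $\Hn$-measure between $C^{-1}r^n$ and $Cr^n$, and is contractible in the concentric ball of radius $Cr$. Then $(X,\Hn)$ supports a weak $(1,1)$-Poincar\'e inequality for upper gradients, with constants depending only on $n$ and $C$.
\end{theorem}

If $X\subset\R^{n+1}$ is rectifiable and Ahlfors regular and $f$ is Lipschitz, then the pointwise Lipschitz constant of $f|_X$ is an upper gradient, and it equals $|\nabla^Xf|$ almost everywhere. So in this case the conclusion gives \eqref{PI} with exponent $1$.

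\begin{proof}[Proof of Theorem \ref{sharp}]
Constants now depend only on $n$ and $p$.

\smallskip
\emph{Step 1: the construction.} Let $D=\R^n\cap B_{1/4}(0)$. Let $(q_j)_{j\ge1}$ run through a countable dense subset of $D$, visiting each of its points infinitely often. Start with $X_0=\R^n$, $\Theta^0=\mathrm{id}$, $r_0=\infty$ and $s_0=1$. At stage $j\ge1$, put
\[
r_j=\min\{r_{X_{j-1}},s_{j-1}\},\qquad z_j=\Theta^{j-1}(q_j),
\]
and choose $s_j>0$ so small that
\begin{equation}\label{sj}
s_j\le\frac{\delta r_j}{100},\qquad s_j^n\le(\delta r_j)^pr_j^n,\qquad s_j\operatorname{Lip}\big((\Theta^{j-1})^{-1}\big)\le2^{-j}.
\end{equation}
Apply Lemma \ref{insert} to $X_{j-1}$, $z_j$, $s_j$ and $L=2j$. This gives a diffeomorphism $\Theta_j$ and a finite set $Y_j$. Put $X_j=\Theta_j(X_{j-1})$ and $\Theta^j=\Theta_j\circ\Theta^{j-1}$. For $j\ge2$ we also require $100s_j$ to be smaller than the least distance between points of $Y_{j-1}$.

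By \eqref{sj}, the maps $\Theta^j$ and their inverses converge uniformly. So the limit $\Theta$ is a homeomorphism of $\R^{n+1}$, and it is the identity outside $B_{1/2}(0)$. Let $X=\Theta(\R^n)$. The homeomorphism $T_j=\Theta\circ(\Theta^j)^{-1}$ takes $X_j$ to $X$, moves points by at most $4s_{j+1}$, and is the identity outside $\bigcup_{i>j}B_{s_i}(z_i)$.

\smallskip
\emph{Step 2: the geometry of $X$.} The points that lie in infinitely many balls $B_{s_i}(z_i)$ form an $\Hn$-null set. Off this set, $\mathbf 1_{X_i}\to\mathbf 1_X$ pointwise. Thus $X$ is rectifiable. Also $\Hn(X_i\triangle X_{i-1})\le Cs_i^n$ by property (a) of good balls, so
\begin{equation}\label{diff}
\Hn(X\triangle X_j)\le Cs_{j+1}^n.
\end{equation}
The tangent planes of $X$ and $X_j$ agree almost everywhere on $X\cap X_j$.

Given $x\in X$ and $r>0$, choose $j\ge0$ with $r_{j+1}<2r\le r_j$, and let $x'=T_j^{-1}(x)$. By \eqref{sj}, the map $T_j$ moves points by at most $\delta r$, and the right side of \eqref{diff} is at most $C(\delta\min\{r,1\})^pr^n$. If $j=0$, then $X_j$ is a plane. If $j\ge1$, the balls $B_{r/2}(x')$ and $B_{2r}(x')$ are $C\delta\omega(r)$-good for $X_j$. In either case, comparing $B_r(x)$ with these two balls shows that
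\[
C^{-1}r^n\le\Hn(X\cap B_r(x))\le Cr^n,
\]
that $X\cap B_r(x)$ is contractible in $X\cap B_{5r}(x)$, and that
\begin{equation}\label{final}
\alpha_p(x,r)\le C\delta\omega(r)+C\delta r\le C\delta\omega(r)\qquad\text{if }r\le1.
\end{equation}
Here we used that $\pi=\mathrm{Id}-\nu\otimes\nu$. By Theorem \ref{Semmes}, $X$ satisfies \eqref{PI} with exponent $1$.

\smallskip
\emph{Step 3: a compact piece.} Let $M=X\cap\bar B_{3/2}(0)$, a closed topological disk. For $x\in M$ and $r\le c$, the ball $B_{\lambda r}(x)$ either lies in $B_{3/2}(0)$ or misses $B_{1/2}(0)$. In the second case $M\cap B_r(x)$ is the intersection of two flat disks, and so it is convex. Hence $M$ is Ahlfors regular, and it satisfies \eqref{PI} with exponent $1$ for $r\le c$. Since $M$ is connected, chaining a bounded number of overlapping balls of radius $c$ gives
\[
\int_M\Big|f-\dashint_Mf\,d\mu\Big|\,d\mu\le C\int_M|\nabla^Mf|\,d\mu.
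\]
This yields \eqref{PI} for $r>c$, once $\lambda$ is increased so that $\lambda c>3$. By Ahlfors regularity, \eqref{final} also holds for $M$, with a larger $C$. Replacing $\delta$ by $\delta/C$, we obtain (i) and (ii).

\smallskip
\emph{Step 4: there is no countable cover.} The map $T_j$ is $2$-bi-Lipschitz on $Y_j$. Hence $T_j(Y_j)\subset M$ has no $j$-bi-Lipschitz embedding in $\R^n$. This set lies within $Cs_j$ of $\Theta(q_j)$. So every nonempty relatively open subset of $\Theta(D)$ contains $T_j(Y_j)$ for infinitely many $j$, and it has no bi-Lipschitz embedding in $\R^n$.

Bi-Lipschitz images of $\R^n$ are closed. If countably many of them covered a neighborhood of $\Theta(0)$ in $M$, then by Baire's theorem one of them would contain a nonempty relatively open subset of $\Theta(D)$. We have just seen that this is impossible. Finally, translate $M$ by $-\Theta(0)$. Since $|\Theta(0)|\le4s_1$, the translated set lies in $B_2(0)$, contains the origin, and satisfies (iii).
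\end{proof}

\end{document}
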